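\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\numberwithin{equation}{section}
\begin{document}

\title{The inverse Galois problem for $E$-operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all connected algebraic groups that are differential Galois groups of systems solved by $E$-functions. Every connected reductive group occurs. In general the only obstruction is an explicit inequality on the unipotent radical.
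\end{abstract}

\section{Introduction}

Let $k\subset\bC$ be the field of algebraic numbers. Consider a series $\sum a_nz^n\in k[[z]]$ that satisfies a linear differential equation over $k(z)$. It is a \emph{$G$-function} if the conjugates of $a_n$ and the common denominators of $a_0,\dots,a_n$ grow at most geometrically. The series $\sum a_nz^n/n!$ is then an \emph{$E$-function}. Let $\cN$ be the ring generated by the $E$-functions, the powers $z^a$ ($a\in\bQ$) and $\log z$. A system
\begin{equation}\label{sys}
zY'=AY,\qquad A\in \mathrm M_n(k[z,1/z]),
\end{equation}
will be called an \emph{$E$-system} if it has a basis of solutions with entries in $\cN$.

Andr\'e \cite{A2} showed in 2000 that every $E$-function is annihilated by an $E$-operator, that is, by the Fourier transform of a $G$-operator. He also showed that the companion system of an $E$-operator is an $E$-system. Manjra and Remmal \cite{MR}, at $0$, and Manjra \cite{Ma}, at infinity, characterized the $E$-operators by two kinds of conditions. One concerns the slopes. The other is arithmetic, and concerns the exponents and the $p$-adic radii of convergence for all $p$.

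By the theorems of Siegel--Shidlovskii and Beukers \cite{Be}, the algebraic relations among values of $E$-functions are governed by the differential Galois groups of these systems. It is therefore natural to ask which groups occur. Without any condition on slopes or arithmetic, the inverse problem on $\Gm$ was solved by Ramis (see \cite[Ch.~11]{PS}). For $E$-systems, particular groups are known: Beukers, Brownawell and Heckman \cite{BBH} and Katz \cite{Ka} obtained classical groups and $G_2$.

We solve the problem for all connected groups (Theorem \ref{main}). Write $G=U\rtimes R$, with $U$ the unipotent radical and $R$ reductive. Then $G$ is the Galois group of an $E$-system if and only if
\begin{itemize}
\item the trivial $R$-module occurs at most once in $U/[U,U]$, and
\item every other irreducible $R$-module occurs at most as many times as it has nonzero weights, counted with multiplicity.
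\end{itemize}
The slopes alone force these inequalities. So the arithmetic condition of \cite{Ma} excludes no connected group. The theorem also covers disconnected groups for which $R$ is generated by $R^\circ$ and its centre. We do not treat the remaining disconnected groups.

The main work is to construct, for each simply connected simple group, an $E$-system with this Galois group whose exponential torus is a \emph{maximal} torus. This is what makes the inequalities sharp. The connection of Frenkel and Gross \cite{FG} has an exponential torus of dimension $\varphi(h)$, where $h$ is the Coxeter number, so it rarely suffices. We use it for $G_2$, $F_4$ and $E_8$. For $E_6$ we use one of the $\theta$-connections of Yun and Chen \cite{Yu,Ch}. Frobenius structures on such connections were constructed by Xu--Zhu \cite{XZ} and Xu--Yi \cite{XY}, and Galois groups of related connections are computed in \cite{FG,KS}. For $E_7$ we use a connection of slope $1/2$, with local data of the kind studied in \cite{Yu,JY}. One elementary bound on denominators (Proposition \ref{den}) shows that all five give $E$-systems. It adapts the Frobenius iteration of Christol and Dwork \cite{CD} to a simple group, under a hypothesis suggested by the Kazhdan--Lusztig map \cite{KL}.

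Section 2 fixes notation. Section 3 states the main theorem and proves that its conditions are necessary. Section 4 treats the classical groups by the Laplace transform, and Section 5 the exceptional groups. Section 6 proves that the conditions are sufficient and gives a consequence for Siegel's problem.

\section{Notations and preliminaries}

\subsection{Differential modules}
The systems \eqref{sys} form the Tannakian category of connections on $\Gm$ over $k$. Let $\Pi$ be its Tannaka group. The Galois group of a system is the image of $\Pi$ in the corresponding representation. If $A\in\g\otimes k[z,1/z]$ with $\g=\mathrm{Lie}\,G$, we speak of a \emph{$G$-system}; it defines a homomorphism $\Pi\to G$. Finite quotients of $\Pi$ are cyclic, generated by the monodromy at $0$.

For a connection $M$, the group $H^1(\Pi,M)$ is its de Rham cohomology $H^1(M)$. This functor is right exact, so $H^2(\Pi,M)=0$. Suppose $M$ is regular at $0$, with monodromy $u$. Deligne's index formula reads
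\begin{equation}\label{index}
\dim H^1(M)=\dim H^0(M)+\Irr(M),
\end{equation}
where $\Irr(M)$ is the sum of the slopes at infinity. If neither $M$ nor its dual has a nonzero horizontal section, then $H^1(M)$ maps onto the local cohomology at $0$, so that
\begin{equation}\label{scott}
\dim\ker(u-1)\le \Irr(M).
\end{equation}
For these facts see \cite[2.9]{Ka}.

If $A\in\g\otimes k[[z]]$ and $A(0)$ is nilpotent, there is a unique solution $\Phi(z)z^{A(0)}$ with $\Phi\in G(k[[z]])$ and $\Phi(0)=1$. We call $\Phi=\sum\Phi_nz^n$ its \emph{holomorphic part}. It satisfies
\begin{equation}\label{Phi}
z\Phi'=A\Phi-\Phi A(0).
\end{equation}

\subsection{The exponential torus}
The Galois group of a system contains the \emph{exponential torus} at infinity, whose character group is the additive group generated by the exponential factors. It also contains the formal monodromy, which normalizes this torus and acts on the exponential factors by turning once around infinity \cite[Ch.~3 and 8]{PS}.

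Let $G$ be connected reductive. We call $\Lambda\in\g$ \emph{generic} if it lies in the Lie algebra of a maximal torus $T$ and $\lambda(\Lambda)\ne0$ for every nontrivial character $\lambda$ of $T$. In that case the exponential factors of
\begin{equation}\label{birk}
zY'=(S+z\Lambda)Y
\end{equation}
in a representation $V$ are the $\lambda(\Lambda)z$, where $\lambda$ runs over the weights of $V$. So the exponential torus is a maximal torus of $G$. For any $S$ and $\Lambda$, the solutions of \eqref{birk} grow at most exponentially in sectors at infinity.

\subsection{Radii of convergence}
For a place $v$ above $p$, normalize $|p|_v=1/p$ and put $\pi_v=p^{-1/(p-1)}$. We use two known results.

First, if an $E$-function has $v$-adic radius of convergence $r_v$, then
\begin{equation}\label{rad}
\prod_v\min(1,r_v/\pi_v)\ne0,
\end{equation}
the product being over the finite places of a number field containing the coefficients. This follows from the corresponding property of $G$-functions \cite[p.~126]{A1}; see also \cite[Remark 2.2]{Ma}.

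Second, let $A$ be a matrix of $v$-integral polynomials with $A(0)$ nilpotent, and suppose that $\Phi$ and $\Phi^{-1}$ converge for $|z|_v<\rho\le1$. The theorem of Christol and Dwork (\cite{CD}, \cite[\S18.5]{Ke}) gives, for large $p$,
\begin{equation}\label{cd}
|\Phi_n|_v\,\rho^n\le n^{c}\qquad(n\ge1),
\end{equation}
where $c$ depends only on the size of $A$.

\subsection{$E$-systems}
An $E$-system is regular at $0$ and has slopes at most $1$ at infinity, by the growth of its solutions.

\begin{lemma}\label{cat}
Among connections on $\Gm$, the $E$-systems are stable under sums, tensor products, duals, subquotients and extensions. An irreducible system with a nonzero solution whose entries are $E$-functions is an $E$-system.
\end{lemma}

\begin{proof}
Sums and tensor products are clear. Subquotients follow by counting dimensions, since a system has at most as many independent solutions in $\cN$ as its rank. The determinant of a fundamental matrix lies in $\cN$ and satisfies an equation of order one, so it has the form $cz^ae^{\beta z}$. This is a unit of $\cN$, which gives duals. Extensions follow by variation of constants, because every element of $\cN$ has a primitive in $\cN$.

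For the last assertion, let $F$ be a nonzero entry of the given solution. By irreducibility, $F$ generates over $k(z)$ a module isomorphic to the dual of the system. By \cite[\S4]{A2} this module is a quotient of the module of an $E$-operator, which is an $E$-system. Finally, a morphism over $k(z)$ between connections on $\Gm$ has no pole on $\Gm$.
\end{proof}

\section{The main theorem}

Let $G$ be a linear algebraic group over $k$. Write $G=U\rtimes R$, with $U$ the unipotent radical, and let $T$ be a maximal torus of $R$. For an irreducible $R$-module $V$, let $m_V$ be the multiplicity of $V$ in $U/[U,U]$.

\begin{theorem}\label{main}
Assume that $G$ is connected or, more generally, that $R$ is generated by $R^\circ$ and its centre. The following conditions are equivalent:
\begin{itemize}
\item[(1)] $G$ is the Galois group of an $E$-system;
\item[(2)] $G$ is the Galois group of a system \eqref{sys} that is regular at $0$ and has slopes at most $1$ at infinity;
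\item[(3)] $G/G^\circ$ is cyclic, $m_V\le1$ for the trivial module, and
\[
m_V\le\dim V-\dim V^T
\]
for every other irreducible $R$-module $V$.
\end{itemize}
\end{theorem}

For example, every connected reductive group occurs, and so does each of its parabolic subgroups. The group $(k^n)^r\rtimes\mathrm{GL}_n$ occurs if and only if $r\le n$.

We have seen that (1) implies (2). In \S\ref{nec} we prove that (2) implies (3). The implication from (3) to (1) rests on the next theorem. For $G$ connected reductive, call a $G$-system \emph{full} if it has three properties:
\begin{itemize}
\item it is an $E$-system in every representation;
\item its Galois group is $G$;
\item for some generic $\Lambda$, its exponential factors are the $\lambda(\Lambda)z$.
\end{itemize}
By Lemma \ref{cat}, the first property need only be checked in one faithful representation.

\begin{theorem}\label{full}
Every connected reductive group $G$ over $k$ has a full $G$-system.
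\end{theorem}

\subsection{Preliminary results}
The first lemma is the usual treatment of the unipotent radical in inverse problems; compare \cite{MS}.

\begin{lemma}\label{lift}
A surjection $\Pi\to R$ lifts to a surjection $\Pi\to G$ if and only if $m_V\le\dim H^1(\Pi,V)$ for every irreducible $R$-module $V$.
\end{lemma}

\begin{proof}
Put $\overline U=U/[U,U]$. If $\Pi\to G$ is surjective, then $H^1(G,V)=\mathrm{Hom}_R(\overline U,V)$ injects into $H^1(\Pi,V)$. This gives the inequality.

Conversely, write $\overline U=\bigoplus V^{m_V}$ and choose, for each $V$, $m_V$ cocycles with independent classes. Together they form a cocycle $c$, which defines a lift $\Pi\to\overline U\rtimes R$. If this lift were not surjective, its image would meet $\overline U$ in a proper $R$-submodule, killed by some nonzero $R$-map $\ell:\overline U\to V$. Then $\ell\circ c$ would factor through $R$. As $H^1(R,V)=0$, it would be a coboundary, against the choice of $c$.

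Since $H^2(\Pi,\cdot)=0$, the homomorphism lifts to $G$ along the lower central series of $U$. A closed subgroup of $G$ that maps onto $\overline U\rtimes R$ is equal to $G$.
\end{proof}

\begin{lemma}\label{small}
Let $G$ be simple, $\Lambda\in\g$ generic and $S\in\g$ nilpotent. Suppose that $S$ and $\Lambda$ generate $\g$. Then for all sufficiently small rational $\varepsilon>0$, the Galois group of $zY'=(\varepsilon S+z\Lambda)Y$ is $G$.
\end{lemma}

\begin{proof}
Let $M$ be a subconnection of rank $d$ of the adjoint system. Choose a generator $\omega=\sum_{i=0}^N\omega_iz^i$ of $\bigwedge^dM$ with coprime polynomial coordinates and $\omega_N\ne0$. Then
\[
z\omega'=(\varepsilon S+z\Lambda-q)\,\omega
\]
for some rational function $q$. As $\omega$ has no zero, $q$ is a polynomial, and by degrees $q=q_0+q_1z$.

The constant term gives $q_0=0$, because $S$ is nilpotent. The terms of degrees $N+1$ and $N$ give
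\[
\Lambda\omega_N=q_1\omega_N,\qquad N\omega_N=\varepsilon S\omega_N+(\Lambda-q_1)\omega_{N-1}.
\]
Let $P$ be the spectral projection onto $\ker(\Lambda-q_1)$. Then $N\omega_N=\varepsilon PS\omega_N$. There are finitely many possibilities for $d$ and $P$, so $N=0$ once $\varepsilon$ is small.

Thus $M$ comes from a subspace of $\g$ stable under $\ad S$ and $\ad\Lambda$, which is an ideal. So $\g$ is irreducible under the Galois group. The Lie algebra of this group is a submodule of $\g$ and contains that of the exponential torus, hence equals $\g$.
\end{proof}

\subsection{Necessary conditions}\label{nec}
Assume (2). The finite group $G/G^\circ$ is a quotient of $\Pi$, hence cyclic. Let $V$ be an irreducible $R$-module. The image of the exponential torus in $R$ lies in a conjugate of $T$. So at least $\dim V^T$ slopes of $V$ are zero, and the others are at most $1$. By \eqref{index},
\[
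\dim H^1(\Pi,V)\le\dim V^R+\dim V-\dim V^T .
\]
Lemma \ref{lift} now gives (3). This argument does not use the hypothesis on the centre of $R$.

\section{The Laplace transform and the classical groups}

\subsection{The Laplace transform}
We use the classical passage from \eqref{birk} to a Fuchsian system of smaller rank \cite{BJL,Ha}.

\begin{lemma}\label{lap}
Let $S=\alpha\beta$, where $\alpha:k^r\to k^N$ is injective, $\beta:k^N\to k^r$, and $\beta\alpha=0$. Put $\Omega(t)=\beta(t-\Lambda)^{-1}\alpha$. Suppose that $W'=-\varepsilon\Omega W$ has a nonzero solution whose entries are $G$-functions of $1/t$. Then $zy'=(\varepsilon S+z\Lambda)y$ has a nonzero solution whose entries are $E$-functions.
\end{lemma}

\begin{proof}
Write $X=(t-\Lambda)^{-1}\alpha W=\sum_{n\ge0}y_nt^{-n-1}$. This is a nonzero vector of $G$-functions of $1/t$, and $((t-\Lambda)X)'=-\varepsilon SX$. Comparing coefficients gives $Sy_0=0$ and
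\[
ny_n=\varepsilon Sy_n+n\Lambda y_{n-1}\qquad(n\ge1).
\]
So $y=\sum y_nz^n/n!$ is the required solution.
\end{proof}

\subsection{The standard representations}

\begin{proposition}\label{class}
Let $G$ be $\mathrm{SL}_n$ $(n\ge2)$, $\mathrm{Sp}_{2n}$ $(n\ge2)$ or $\mathrm{SO}_N$ $(N\ge7)$. There is a full $G$-system $zY'=(\varepsilon S+z\Lambda)Y$ with $S$ nilpotent.
\end{proposition}

\begin{proof}
We shall find a generic diagonal $\Lambda$, with $\Lambda e_j=\lambda_je_j$, and an element $S=\alpha\beta\in\g$, such that
\begin{itemize}
\item[(a)] the hypotheses of Lemma \ref{lap} hold for every rational $\varepsilon$;
\item[(b)] the nonzero root components of $S$ generate $\g$.
\end{itemize}
This suffices. Indeed $S^2=0$, and distinct roots take distinct nonzero values on $\Lambda$, so $S$ and $\Lambda$ generate $\g$. By Lemma \ref{small} the Galois group is $G$ for small $\varepsilon$. The standard representation is then irreducible, and it is an $E$-system by Lemmas \ref{lap} and \ref{cat}.

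\emph{Types $A$ and $C$} (compare \cite[Ch.~2]{Ka}). Take any generic diagonal $\Lambda$, and $r=1$, $\alpha(1)=\sum e_j$, $\beta(e_j)=a_j$. For $\mathrm{SL}_n$, choose nonzero rationals $a_j$ with sum $0$. For $\mathrm{Sp}_{2n}$, take a symplectic basis $e_{\pm1},\dots,e_{\pm n}$ and $a_j=\mathrm{sign}(j)$. Then $S\in\g$, and all its root components are nonzero. The algebraic function $W=\prod(1-\lambda_j/t)^{-\varepsilon a_j}$ gives (a).

\emph{Types $B$ and $D$.} Let $N=2n+1$ or $2n$. Take a basis $e_j$ with $|j|\le n$, omitting $j=0$ when $N$ is even, whose only nonzero products are $\langle e_j,e_{-j}\rangle=1$. Thus $\lambda_{-j}=-\lambda_j$. For $u=\sum u_je_j$ and $v=\sum v_je_j$, put
\[
\alpha(x_1,x_2)=x_1u+x_2v,\qquad \beta(y)=(\langle v,y\rangle,-\langle u,y\rangle).
\]
Then $S\in\mathfrak{so}_N$, and its component on $e_j\wedge e_l$ is $\pm(u_jv_l-u_lv_j)$. Moreover
\[
\Omega(t)=\sum_j\frac{\Omega_j}{t-\lambda_j},\qquad
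\Omega_j=\begin{pmatrix}u_jv_{-j}&v_jv_{-j}\\-u_ju_{-j}&-v_ju_{-j}\end{pmatrix}.
\]
We choose the data so that $\Omega$ comes from a hypergeometric system. Put
\[
H_0=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad H_1=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad H_\infty=-H_0-H_1 .
\]
The system
\begin{equation}\label{hyp}
\frac{dw}{dx}=-\varepsilon\Big(\frac{H_0}{x}+\frac{H_1}{x-1}\Big)w
\end{equation}
is equivalent to the equation of ${}_2F_1(\varepsilon,-\varepsilon;1;x)$.

In type $B$, let $d=n-1$ and $\sigma_0=0$. In type $D$, let $d=n-2$ and $\sigma_0=2$. Substitute $x=\sigma^d$ and $s=(\sigma-\sigma_0)/(\sigma-\kappa)$, with $\kappa\in k$ to be chosen. The matrix form $H_0\,dx/x+H_1\,dx/(x-1)$ becomes a form on the $s$-line with simple poles only. Its residues are $d\cdot H_0$ at $\sigma=0$, $H_1$ at each $d$-th root of unity, and $d\cdot H_\infty$ at $\sigma=\infty$. It has no pole at $s=\infty$.

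Exactly $n$ of the poles have $s\ne0$. Call them $s=\lambda_1^2,\dots,\lambda_n^2$, with $\lambda_n=1$ corresponding to $\sigma=\infty$. As functions of $\kappa$, the other $\lambda_j$ have distinct finite branch points, so $\lambda_1,\dots,\lambda_n$ are linearly independent over $\bC$. A nontrivial rational relation among their values therefore forces $\kappa$ to have degree bounded in terms of $n$. Choosing $\kappa$ of larger degree makes $\Lambda$ generic.

Now define $u$ and $v$ as follows:
\begin{itemize}
\item if $j$ corresponds to a root of unity, $(u_{\pm j},v_{\pm j})=(\sqrt{-1},0)$;
\item in type $D$, if $j$ corresponds to $\sigma=0$, $(u_{\pm j},v_{\pm j})=(0,\sqrt d)$;
\item in type $B$, $(u_0,v_0)=(0,\sqrt{2d})$;
\item $(u_n,v_n)=(1,1)$ and $(u_{-n},v_{-n})=(d,-d)$.
\end{itemize}
The matrices $\Omega_j$ are, respectively, $H_1$, $d\cdot H_0$, $2d\cdot H_0$ and $\Omega_{\pm n}=d\cdot(H_\infty\mp I)$. Their sum $\beta\alpha$ is zero. Substituting $s=t^2$, we see that the solutions of $W'=-\varepsilon\Omega W$ are
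\[
W=\Big(\frac{t-1}{t+1}\Big)^{\varepsilon d}w(\sigma^d),
\]
where $w$ solves \eqref{hyp}. The point $t=\infty$ corresponds to the ordinary algebraic point $x=\kappa^d$ of \eqref{hyp}. A hypergeometric operator with rational parameters is a $G$-operator. So its solutions at that point, with algebraic initial values, are $G$-functions \cite{A1}, and this property survives the algebraic substitution. This proves (a).

Finally, $(u_{\pm n},v_{\pm n})$ is proportional to no $(u_j,v_j)$ with $|j|<n$. So $S$ has nonzero components on all the roots $\pm\epsilon_n\pm\epsilon_j$ ($j<n$), and in type $B$ on $\pm\epsilon_n$. These root spaces generate $\g$, which proves (b).
\end{proof}

\subsection{The spin representations}
To pass to the simply connected cover we go through the $p$-adic radii, as in \cite{MR,Ma}.

\begin{proposition}\label{spin}
The $\mathrm{SO}_N$-system of Proposition \ref{class} is full as a $\mathrm{Spin}_N$-system.
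\end{proposition}

\begin{proof}
Only the property of being an $E$-system needs proof. Let $\Phi$ be the holomorphic part, taken in a faithful representation of $\mathrm{Spin}_N$, and let $\overline\Phi$ be its image in $\mathrm{SO}_N$. The entries of $\overline\Phi$ are $E$-functions. Let $\rho_v$ be the minimum of $\pi_v$ and of their $v$-adic radii. By \eqref{rad}, $\sum_v\log(\pi_v/\rho_v)<\infty$.

Let $p$ be odd. The ring of analytic functions on a closed disc of $\bC_p$ is principal, and its units are squares. So every double cover of the disc that is \'etale is trivial. Hence $\overline\Phi$ lifts to $\mathrm{Spin}_N$ on every closed disc $|z|_v\le\rho<\rho_v$, and the lift with value $1$ at $0$ is $\Phi$. Thus $\Phi$ and $\Phi^{-1}$ converge for $|z|_v<\rho_v$.

Exclude finitely many places, so that $\varepsilon S$ and $\Lambda$ are integral and \eqref{cd} applies. Let $i\le n$. If $p>n$, the recurrence $(i-\ad\varepsilon S)\Phi_i=\Lambda\Phi_{i-1}$ shows that $\Phi_i$ is integral. If $p\le n$, then $|i!|_v\pi_v^{-i}\le n^2$, so \eqref{cd} gives
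\[
\log|i!\,\Phi_i|_v\le n\log(\pi_v/\rho_v)+(c+2)\log n .
\]
By Chebyshev's estimate, the sum of these bounds over the places above primes $p\le n$ is $O(n)$. At each excluded place, the recurrence shows that $\Phi_n$ grows at most geometrically. So the common denominators of the $i!\,\Phi_i$, $i\le n$, grow at most geometrically.

Every conjugate of $\Phi$ is entire of exponential type, because it comes from a system of the form \eqref{birk}. The entries of $\Phi$ are holonomic by \eqref{Phi}. They are therefore $E$-functions.
\end{proof}

\section{Denominators of solutions and the exceptional groups}

In this section $G$ is a simply connected simple Chevalley group of rank $l$. Let $\mu$ be a rational cocharacter of its split maximal torus, with integer weights on $\g$. It defines a grading $\g=\bigoplus\g(i)$. Let $P$ be the parabolic subgroup with Lie algebra $\g(\ge0)$. We fix an integer $m\ge2$ and an element $e\in\g(1)$, and consider the condition
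\begin{equation}\label{star}
\g=\g(\ge1-2m),\qquad\text{and}\qquad Z_G(e)\cdot\g(\ge1-m)\ \text{ is dense in }\g .
\end{equation}

\subsection{A bound for the denominators}
Fix a faithful representation of $G$ over $\bZ$, and let $c$ be the largest difference between two weights of $\mu$ on it. Embed $k$ in $\bC_p$, and let $\cO$ be the ring of integers of $\bC_p$.

\begin{proposition}\label{den}
Assume \eqref{star}. Let $A\in\g(\cO[[t]])$, with $A(0)$ in the closure $\mathcal C$ of the $G(\bC_p)$-orbit of $e$. Then the holomorphic part of $tY'=AY$ satisfies
\[
|\Phi_n|\le|n!|^{-m}\,p^{\,c\lfloor\log_pn\rfloor}\qquad(n\ge1).
\]
\end{proposition}

\begin{proof}
Consider the pairs in $\mathcal C\times\g$ that are conjugate to an element of $\g(\ge1)\times\g(\ge1-m)$. They form a closed set, because these subspaces are $P$-stable and $G/P$ is projective. By \eqref{star} this set is dense, so it is all of $\mathcal C\times\g$. Since $G(\bC_p)=P(\bC_p)G(\cO)$, the conjugating element can always be taken in $G(\cO)$.

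If $p\nmid j$, then $j-\ad A(0)$ is invertible on $\g(\cO)$, because $A(0)$ is nilpotent. For $\xi\in\g(\cO)$, smoothness of $G$ gives an element of $G(\cO[[t]])$ congruent to $1+t^j\xi$ modulo $t^{j+1}$. The corresponding gauge transformation adds $(j-\ad A(0))\xi$ to the coefficient of $t^j$ in $A$, and leaves the earlier coefficients unchanged. So we can remove successively all the terms with $p\nmid j$.

We obtain $g\in G(\cO[[t]])$, with $g(0)=1$, which transforms $A$ into $B(t^p)$, where $B(u)=\sum B_ju^j$ is integral and $B_0=A(0)$. Conjugating everything by an element of $G(\cO)$ does not change norms. By the first paragraph we may thus assume that $B_0\in\g(\ge1)$ and $B_1\in\g(\ge1-m)$. With \eqref{star}, this gives $B_j\in\g(\ge1-jm)$ for all $j$. Put
\[
\widetilde A(s)=p^{-1}\Ad(p^\mu)\,B(p^ms).
\]
The component of weight $i$ of $B_j$ is multiplied by $p^{jm+i-1}$, so $\widetilde A$ is integral. Also $\widetilde A(0)\in\mathcal C$, since $\mathcal C$ is a $G$-stable cone. Hence $\widetilde A$ satisfies the hypotheses of the proposition. Let $\widetilde\Phi$ be its holomorphic part. By the uniqueness in \eqref{Phi},
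\[
\Phi(t)=g(t)^{-1}\,p^{-\mu}\,\widetilde\Phi(t^p/p^m)\,p^{\mu}.
\]

We argue by induction on $n$, for all $A$ at once. The last formula bounds $|\Phi_n|$ by the maximum of $1$ and of the numbers $p^{mi+c}|\widetilde\Phi_i|$, $1\le i\le n/p$. By induction, each of these is at most
\[
p^{mi+c}\,|i!|^{-m}p^{c\lfloor\log_pi\rfloor}=|(pi)!|^{-m}p^{c\lfloor\log_p(pi)\rfloor}.
\]
This is at most the asserted bound, since $pi\le n$.
\end{proof}

For $f\in\g(1-m)$, put $\Lambda=e+f$ and consider the system
\begin{equation}\label{tsys}
t\,\frac{dY}{dt}=(e+tf)\,Y .
\end{equation}
The substitutions $t=z^m$ and $Z=z^\mu Y$ turn it into
\begin{equation}\label{zsys}
zZ'=(\mu+mz\Lambda)Z .
\end{equation}

\begin{corollary}\label{isE}
Under \eqref{star}, the pull-back of \eqref{tsys} by $t=z^m$ is an $E$-system.
\end{corollary}

\begin{proof}
Let $\Phi(t)$ be the holomorphic part of \eqref{tsys}. Proposition \ref{den} shows that $n!^m\,\mathrm{lcm}(1,\dots,n)^{\lceil c\rceil}\Phi_n$ is integral at every place where $e$ and $f$ are integral. At the finitely many other places, \eqref{Phi} gives geometric growth. Now $n!^m$ divides $(mn)!$, and by \eqref{zsys} every conjugate of $\Phi(z^m)$ has exponential type. So the entries of $\Phi(z^m)$ are $E$-functions.
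\end{proof}

\begin{lemma}\label{max}
Suppose that $\Lambda$ is generic. The Galois group $H$ of \eqref{tsys} is connected, reductive and of rank $l$. Its Weyl group contains an element $w$ all of whose eigenvalues are primitive $m$-th roots of unity.
\end{lemma}

\begin{proof}
The monodromy at $0$ is unipotent, so $H$ is connected. By \eqref{zsys}, the exponential factors are the $m\lambda(\Lambda)t^{1/m}$, and the exponential torus is a maximal torus of $G$. The formal monodromy multiplies these factors by a primitive $m$-th root of unity, which gives $w$. The roots of the unipotent radical of $H$ form a $w$-stable set contained in an open half-space. Their sum is fixed by $w$, so the set is empty.
\end{proof}

\subsection{The groups $G_2$, $F_4$, $E_6$ and $E_8$}

\begin{proposition}\label{four}
Each of these four groups has a full system.
\end{proposition}

\begin{proof}
Let $\mu$ take the value $1$ on every simple root, except that in type $E_6$ it takes the value $0$ on the branch node. The highest root has weight $m-1$, where $m=6,12,9,30$ respectively. In each case
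\[
\varphi(m)=l,\qquad\dim\g(1)=\dim\g(0),\qquad \g=\g(\ge1-m).
\]
In particular \eqref{star} holds for every $e\in\g(1)$.

Reduce the grading modulo $m$. The part of degree $0$ is $\g(0)$, and the part of degree $1$ is $\g(1)\oplus\g(1-m)$. By Vinberg \cite{Vi}, the nilpotent elements of the latter form finitely many orbits, each of dimension at most $\dim\g(0)$. So we can choose $\Lambda=e+f$ not nilpotent.

Let $\zeta$ be a primitive $m$-th root of unity. Then $\Ad(\zeta^\mu)\Lambda=\zeta\Lambda$. Hence the values of the weights on the semisimple part of $\Lambda$ form a nonzero $\bZ[\zeta]$-module. Its rank is at least $\varphi(m)=l$, so no nonzero weight vanishes there. The semisimple part is thus regular, and $\Lambda$ is generic.

In Lemma \ref{max}, the element $w$ acts irreducibly on the rational weight space. So the root system of $H$ is irreducible of rank $l$, and $m$ divides one of its degrees. This excludes the classical types: their degrees are at most $2l<m$ when $l=2,4,8$, and none is divisible by $9$ when $l=6$. Therefore $H=G$.

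Pulling back by $t=z^m$ does not change a connected Galois group. Corollary \ref{isE} completes the proof.
\end{proof}

\subsection{The group $E_7$}
No integer $m$ satisfies $\varphi(m)=7$, so another construction is needed. We take $m=2$.

Let $V_j$ be the irreducible $\mathfrak{sl}_2$-module of highest weight $j$, with weight vectors $v_j,v_{j-2},\dots,v_{-j}$. Let $W$ be the standard module of $\mathfrak{sp}_6$, and let $W_2\subset\bigwedge^2W$ and $W_3\subset\bigwedge^3W$ be the irreducible submodules of dimension $14$. We use the standard decompositions
\begin{gather*}
\mathfrak e_7=\mathfrak{sl}_2\oplus\mathfrak f_4\oplus(V_2\otimes\mathbf{26}),\\
\mathfrak f_4=\mathfrak{sl}_2\oplus\mathfrak{sp}_6\oplus(V_1\otimes W_3),\qquad
\mathbf{26}=(V_1\otimes W)\oplus W_2 .
\end{gather*}
Let $(e_1,h_1,f_1)$ and $(e_2,h_2,f_2)$ be standard bases of the two copies of $\mathfrak{sl}_2$, the second being the one in $\mathfrak f_4$. Put $e=e_1+e_2$ and $h=h_1+h_2$. Under the diagonal $\mathfrak{sl}_2$ and $\mathfrak{sp}_6$,
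\begin{equation}\label{e7}
\g=(V_3\otimes W)\oplus\big(V_2\otimes(W_2\oplus k^2)\big)\oplus\big(V_1\otimes(W_3\oplus W)\big)\oplus\mathfrak{sp}_6 .
\end{equation}
In particular the centralizer $\g^e$ has dimension $6+16+20+21=63$.

Write $W=W^+\oplus W^-$ with $W^\pm$ Lagrangian. Let $\nu\in\mathfrak{sp}_6$ act by $\pm1$ on $W^\pm$, and put $\mu=(h+\nu)/2$. Then $e\in\g(1)$. From \eqref{e7}, the weights of $\mu$ are $0,\pm1,\pm2$, with
\[
\dim\g(0)=49,\qquad\dim\g(\pm1)=35,\qquad\dim\g(\pm2)=7 .
\]

\begin{lemma}\label{key}
There is $f_0\in\g(-1)$ such that $\ad f_0$ maps $\g^e\cap\g(-1)$ bijectively onto $\g(-2)$.
\end{lemma}

\begin{proof}
By \eqref{e7},
\begin{align*}
\g^e\cap\g(-1)&=\mathrm{Sym}^2W^-\oplus\big(v_1\otimes{\textstyle\bigwedge^3}W^-\big),\\
\g(-2)&=(v_{-3}\otimes W^-)\oplus\big(v_{-2}\otimes{\textstyle\bigwedge^2}W^-\big)\oplus\big(v_{-1}\otimes{\textstyle\bigwedge^3}W^-\big),
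\end{align*}
where $\mathrm{Sym}^2W^-\subset\mathfrak{sp}_6$. The part of $W_2$ of $\nu$-weight zero is $\mathfrak{sl}(W^+)$. Choose in it an element $a$ with a cyclic vector $b\in W^+$. For $x\in k$, put
\[
f_0=v_{-3}\otimes b+v_{-2}\otimes a+xf_2\in\g(-1).
\]

View $\xi\in\mathrm{Sym}^2W^-$ as a symmetric bilinear form on $W^+$. Then
\[
[\xi,f_0]=v_{-3}\otimes\xi b+v_{-2}\otimes\xi a .
\]
This vanishes only if $b$ lies in the kernel of $\xi$ and $a$ is self-adjoint for $\xi$. In that case the kernel is $a$-stable and contains $b$, so $\xi=0$. Thus $\ad f_0$ maps $\mathrm{Sym}^2W^-$ bijectively onto the first two summands of $\g(-2)$, independently of $x$.

Finally, $\ad f_2$ maps the line $v_1\otimes\bigwedge^3W^-$ onto the third summand. So the determinant of our map is a polynomial of degree one in $x$, and it is nonzero for all $x$ but one.
\end{proof}

\begin{proposition}\label{seven}
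The simply connected group of type $E_7$ has a full system.
\end{proposition}

\begin{proof}
\emph{Step 1: the condition \eqref{star}.} By Lemma \ref{key}, $[\g^e,f_0]+\g(\ge-1)=\g$. So the map $Z_G(e)\times\g(\ge-1)\to\g$ has surjective differential at $(1,f_0)$. This proves \eqref{star} with $m=2$.

\emph{Step 2: the choice of $f$.} Let $\mathfrak k$ and $\mathfrak p$ be the even and odd parts of $\g$, and let $K$ be the connected subgroup with Lie algebra $\mathfrak k$. We have $\dim\mathfrak p-\dim\mathfrak k=70-63=l$. By \cite{KR}, $\mathfrak p$ then contains a Cartan subalgebra $\mathfrak c$ of $\g$, and $K\cdot\mathfrak c$ is dense in $\mathfrak p$.

A vector of $\mathfrak p$ orthogonal to $[\mathfrak k,e+f_0]+\g(-1)$ lies in $\g(-1)$ and commutes with both $e$ and $f_0$. It is zero by Lemma \ref{key}. So $K\cdot(e+\g(-1))$ contains a dense open subset of $\mathfrak p$, and hence a dense open subset of $\mathfrak c$. The generic elements are Zariski dense in $\mathfrak c$. We can therefore choose $f\in\g(-1)$ such that $\Lambda=e+f$ is generic.

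\emph{Step 3: the Galois group.} In Lemma \ref{max} we have $w=-1$. So the irreducible components of the root system of $H$ are of type $A_1$, $D_{2j}$ or $E_7$. Suppose $H\ne G$. Since the rank is odd, there is a component of type $A_1$. Then $H$ lies in a subgroup of type $A_1D_6$ and preserves the decomposition
\[
\g=\mathfrak{sl}_2\oplus\mathfrak{so}_{12}\oplus(V_1\otimes\Delta),
\]
where $\Delta$ is a half-spin representation, of dimension $32$.

The three summands are self-dual. They have no $H$-invariants, because $w=-1$. Every root contributes a slope $1/2$, so their irregularities are $1$, $30$ and $32$. The logarithm $e'+e''\in\mathfrak{sl}_2\oplus\mathfrak{so}_{12}$ of the monodromy is conjugate to $e$. Its kernel on $\g$ thus has dimension $63=1+30+32$, and \eqref{scott} must be an equality on each summand.

On the first summand this says that $e'\ne0$. On the third it says that $V_1\otimes\Delta$ has $32$ Jordan blocks. Now $V_1\otimes V_j$ has $\min(2,j+1)$ blocks. So all the Jordan blocks of $e''$ on $\Delta$ have size at most $2$.

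Let $h''=(a_1,\dots,a_6)$ be the neutral element of an $\mathfrak{sl}_2$-triple for $e''$, with integers $a_1\ge\dots\ge a_5\ge|a_6|$. One of the two numbers $(a_1+\dots+a_5\pm a_6)/2$ is a weight of $h''$ on $\Delta$, hence is at most $1$. Therefore $a_1+a_2+a_3+a_4\le2$. So either $a_2=0$, or $h''=(1,1,0,0,0,0)$. In both cases the centralizer of $h''$ in $\mathfrak{so}_{12}$ has dimension at least $32$. The centralizer of $e''$ is at least as large, whereas it should have dimension $30$. This contradiction shows that $H=G$.

By Corollary \ref{isE}, the pull-back by $t=z^2$ is full.
\end{proof}

\section{Sufficient conditions}

\begin{proof}[Proof of Theorem \ref{full}]
The group $G$ is a quotient, by a finite central subgroup, of $\widetilde G=G_0\times G_1\times\dots\times G_r$. Here $G_0$ is a torus and the other factors are simple and simply connected. It suffices to treat $\widetilde G$.

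For $G_0$, take $zY'=z\Lambda_0Y$ with $\Lambda_0$ generic. For $i\ge1$, take the full $G_i$-system given by Proposition \ref{class}, \ref{spin}, \ref{four} or \ref{seven}, with generic element $\Lambda_i$. In the $i$-th system replace $z$ by $c_iz$, where $c_i\in k^*$ is chosen of large degree over a number field containing all the $\lambda(\Lambda_j)$ and the preceding $c_j$. Then $(\Lambda_0,c_1\Lambda_1,\dots,c_r\Lambda_r)$ is generic.

The direct sum is an $E$-system whose exponential torus is a maximal torus of $\widetilde G$. The Lie algebra of its Galois group is therefore the sum of a Cartan subalgebra and of some root spaces. It maps onto the Lie algebra of each $G_i$, so it contains all the root spaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove that (3) implies (1). The hypothesis on $R$ and the cyclicity of $R/R^\circ$ show that $R$ is generated by $R^\circ$ and one central element of finite order $N$. So $R$ is a quotient of $R^\circ\times\bZ/N\bZ$.

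Take a full $R^\circ$-system together with the equation $zy'=y/N$. As $R^\circ$ is connected, their sum has Galois group $R^\circ\times\bZ/N\bZ$. We obtain a surjection $\Pi\to R$ under which every $R$-module $V$ is an $E$-system. Every nonzero weight of $V$ contributes a slope equal to $1$. By \eqref{index},
\[
\dim H^1(\Pi,V)=\dim V^R+\dim V-\dim V^T .
\]
By (3) and Lemma \ref{lift}, the surjection lifts to a surjection $\Pi\to G$.

A faithful representation of $G$ now gives a system with Galois group $G$. Its composition factors are $R$-modules, so it is an $E$-system by Lemma \ref{cat}.
\end{proof}

Siegel asked whether every $E$-function is a polynomial in hypergeometric ones. Fres\'an and Jossen \cite{FJ} gave a counterexample. The case of $E_8$ alone shows that the answer stays negative when many more operations are allowed.

\begin{corollary}
There is an $E$-function $F$ with the following property. Let $\bC(z)=L_0\subset\dots\subset L_r$ be a tower of Picard--Vessiot extensions, each of one of three kinds:
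\begin{itemize}
\item[(1)] a finite extension;
\item[(2)] the extension defined by a linear equation of order less than $248$ over the preceding field;
\item[(3)] the extension defined by a generalized hypergeometric equation, with arbitrary complex parameters, whose argument is an algebraic function of $z$ lying in the preceding field.
\end{itemize}
Then $F\notin L_r$.
\end{corollary}

\begin{proof}
Take the $E_8$-system of Proposition \ref{four} in the adjoint representation. Let $F$ be a nonzero entry of the solution $\Phi(z^{30})e$.

For any linear equation over $L_i$, the Galois group over $L_{i+1}$ is a normal subgroup of the group over $L_i$, and the quotient is a quotient of $\mathrm{Gal}(L_{i+1}/L_i)$. The simple factors of the Galois groups of hypergeometric equations are classical or of type $G_2$ (\cite{BH}, \cite[Ch.~3]{Ka}). By the preceding remark, no new simple factor appears when such an equation is considered over some $L_i$. Moreover $E_8$ has no nontrivial representation of dimension less than $248$.

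So no group $\mathrm{Gal}(L_{i+1}/L_i)$ has $E_8$ as a quotient, and our system still has Galois group $E_8$ over $L_r$. The function $F$ generates a nontrivial irreducible module under this group, so it does not lie in $L_r$.
\end{proof}

\begin{thebibliography}{BBH}
\bibitem[A1]{A1} Y. Andr\'e, \emph{$G$-functions and Geometry}, Vieweg, 1989.
\bibitem[A2]{A2} Y. Andr\'e, S\'eries Gevrey de type arithm\'etique I, \emph{Ann. of Math.} 151 (2000).
\bibitem[BJL]{BJL} W. Balser, W. Jurkat, D. Lutz, On the reduction of connection problems for differential equations with an irregular singular point to ones with only regular singularities I, \emph{SIAM J. Math. Anal.} 12 (1981).
\bibitem[Be]{Be} F. Beukers, A refined version of the Siegel--Shidlovskii theorem, \emph{Ann. of Math.} 163 (2006).
\bibitem[BBH]{BBH} F. Beukers, W. D. Brownawell, G. Heckman, Siegel normality, \emph{Ann. of Math.} 127 (1988).
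\bibitem[BH]{BH} F. Beukers, G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989).
\bibitem[Ch]{Ch} T.-H. Chen, Vinberg's $\theta$-groups and rigid connections, \emph{Int. Math. Res. Not.} (2017).
\bibitem[CD]{CD} G. Christol, B. Dwork, Effective $p$-adic bounds at regular singular points, \emph{Duke Math. J.} 62 (1991).
\bibitem[FG]{FG} E. Frenkel, B. Gross, A rigid irregular connection on the projective line, \emph{Ann. of Math.} 170 (2009).
\bibitem[FJ]{FJ} J. Fres\'an, P. Jossen, A non-hypergeometric $E$-function, \emph{Ann. of Math.} 194 (2021).
\bibitem[Ha]{Ha} J. Harnad, Dual isomonodromic deformations and moment maps to loop algebras, \emph{Comm. Math. Phys.} 166 (1994).
\bibitem[JY]{JY} K. Jakob, Z. Yun, A Deligne--Simpson problem for irregular $G$-connections over $\mathbb P^1$, preprint, 2023.
\bibitem[KS]{KS} M. Kamgarpour, D. Sage, Differential Galois groups of $G$-connections with Coxeter singularities, arXiv:2309.11742.
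\bibitem[Ka]{Ka} N. Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Studies 124, 1990.
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, Fixed point varieties on affine flag manifolds, \emph{Israel J. Math.} 62 (1988).
\bibitem[Ke]{Ke} K. Kedlaya, \emph{$p$-adic Differential Equations}, Cambridge University Press, 2010.
\bibitem[KR]{KR} B. Kostant, S. Rallis, Orbits and representations associated with symmetric spaces, \emph{Amer. J. Math.} 93 (1971).
\bibitem[Ma]{Ma} S. Manjra, Arithmetic differential equations and $E$-functions, arXiv preprint, November 2005.
\bibitem[MR]{MR} S. Manjra, S.-E. Remmal, \'Equations diff\'erentielles $p$-adiques et s\'eries Gevrey arithm\'etiques, \emph{Math. Ann.} 334 (2006).
\bibitem[MS]{MS} C. Mitschi, M. Singer, Connected linear groups as differential Galois groups, \emph{J. Algebra} 184 (1996).
\bibitem[PS]{PS} M. van der Put, M. Singer, \emph{Galois Theory of Linear Differential Equations}, Springer, 2003.
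\bibitem[Vi]{Vi} E. Vinberg, The Weyl group of a graded Lie algebra, \emph{Math. USSR Izv.} 10 (1976).
\bibitem[XY]{XY} D. Xu, L. Yi, Frobenius structure on rigid connections and arithmetic applications, arXiv:2603.09252.
\bibitem[XZ]{XZ} D. Xu, X. Zhu, Bessel $F$-isocrystals for reductive groups, \emph{Invent. Math.} 227 (2022).
\bibitem[Yu]{Yu} Z. Yun, Epipelagic representations and rigid local systems, \emph{Selecta Math.} 22 (2016).
\end{thebibliography}

\end{document}
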